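\documentclass[12pt,a4paper]{amsart}
\usepackage{amssymb,latexsym}

\def\N{\mathbb N}
\def\Z{\mathbb Z}
\def\D{\mathbb D}
\def\T{\mathbb T}
\def\E{\mathbb E}
\def\HH{{\mathcal H}}
\def\K{{\mathcal K}}
\def\B{{\mathcal B}}
\def\M{{\mathcal M}}
\def\W{{\mathcal W}}
\def\Hank{{\rm Hank}}
\newtheorem{lem}{LEMMA}
\newtheorem{theo}[lem]{THEOREM}
\newtheorem{coro}[lem]{COROLLARY}
\newtheorem{prop}[lem]{PROPOSITION}
\newtheorem{remark}[lem]{Remark}

\begin{document}
\title[Hankel operators on the polydisc]{Truncations of Hankel operators on the polydisc}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Triangular truncation preserves the boundedness of Hankel operators on the disc. We prove that it does not on the bidisc. From three variables on, a multiplier acting in one coordinate preserves bounded Hankel matrices only if it preserves all bounded matrices. The reason is that every matrix is, with control of the norm, a compression of a scalar Hankel operator on the bidisc. These operators therefore contain a complemented copy of $\B(\ell^2)$. The space they form is isomorphic neither to a quotient of $L^\infty$ nor to a Banach lattice, and it fails the approximation property.
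\end{abstract}
\keywords{Hankel operator, truncation, polydisc, Schur multiplier, weak product}
\subjclass{47B35 (32A35 42B30 46B28 47B49)}

\maketitle

\section{Statement of the results}

We study the truncation problem for Hankel operators in several variables, and the structure of the space of these operators. Let $b=(b_m)_{m\in\N^d}$ be a sequence, identified with the power series $\sum b_mz^m$. The (small) {\sl Hankel operator} $H_b$ acts on $\HH^2(\D^d)=\ell^2(\N^d)$ by the matrix $(b_{m+n})$. On polynomials, its bilinear form is
$$\Gamma_b(f,g)=\sum_{m,n}b_{m+n}\widehat f(n)\widehat g(m)=\langle b,fg\rangle,
\qquad \langle b,u\rangle:=\sum_m b_m\widehat u(m).$$
We write $\Hank_d$ for the Banach space of bounded Hankel operators. It is the dual of the {\sl weak product} $\W_d$, the space of sums $\sum f_ig_i$ normed by the infimum of $\sum\|f_i\|_2\|g_i\|_2$. For $E\subset\N^d\times\N^d$, the {\sl truncation} $\Pi_E(H_b)$ is obtained by deleting the entries with $(m,n)\notin E$. Its form is denoted by $\Gamma_b^E$.

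For $d=1$, Bonami and Bruna \cite{BB} deduced from the theorem of Lacey and Thiele \cite{LT} that $\Pi_E$ is bounded on $\Hank_1$ when $E=\{m\ge\beta n+\gamma\}$, $\beta\ne-1$. Bonami, Grellier and Kacim \cite{BGK} obtained a multilinear version. Both papers begin by identifying the symbols of the bounded operators through factorization. For $d\ge2$, the corresponding statement is that bounded Hankel operators have bounded symbols, or equivalently symbols in product BMO. It was published in \cite{FL}, \cite{LTe}, but the proof has a gap, see \cite{HTV}. Bampouras and Perfekt \cite{BP} recently proved it for operators in a Schatten class on the bidisc. Together with \cite{LT}, the full statement would extend the truncation theorem to every dimension. We shall see that the situation is very different.

Call $E\subset\N^2\times\N^2$ {\sl triangular} if, for all $n\in\N^2$ and $m_2\in\N$, one has $(m,n)\in E$ and $(n,m)\notin E$ as soon as $m_1$ is large enough. Examples are $\{m_1\ge\beta n_1+\gamma\}$ with $\beta>0$, and the lower triangle of the matrix in any enumeration of the monomials.

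Let $\M_d$ be the set of functions $\psi$ on $\N\times\N$ such that the matrix $(\psi(m_1,n_1)b_{m+n})$ is bounded whenever $H_b\in\Hank_d$. This set decreases with $d$. It contains the {\sl Schur multipliers}, that is, the functions which preserve all bounded matrices. Indeed, by Grothendieck's theorem \cite[Chapter 5]{P1}, these are the functions $\psi(m,n)=\langle\xi_m,\eta_n\rangle$ with $(\xi_m)$ and $(\eta_n)$ bounded in a Hilbert space.

\begin{theo}\label{main}
{\rm(i)} For every triangular set $E$, there is a bounded Hankel operator on the bidisc whose truncation $\Pi_E(H_b)$ is unbounded.

{\rm(ii)} For $d\ge3$, $\M_d$ is exactly the set of Schur multipliers.

{\rm(iii)} One has $\M_1\supsetneq\M_2\supsetneq\M_3=\M_4=\cdots$.
\end{theo}

So no nontrivial one-variable multiplier theorem survives in three variables, and three is the least such dimension. The phenomenon is special to linear operators. Let $H_b^{(s)}$ be the $s$-linear Hankel operator from $(\HH^2(\D^d))^s$ to $\HH^2(\D^d)$, whose entries are $b_{m^0+\dots+m^s}$.

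\begin{prop}\label{multi}
Let $s\ge2$, and let $\psi$ be a function on $\N^{s+1}$ which preserves bounded $s$-linear Hankel operators on the disc. Then $\psi(m_1^0,\dots,m_1^s)$ preserves them on $\D^d$ for every $d$. In particular, the truncation theorem of \cite{BGK} holds on all polydiscs for $s\ge2$.
\end{prop}

Our second main result explains Theorem \ref{main}.

\begin{theo}\label{structure}
For $d\ge2$, the space $\Hank_d$ has a complemented subspace isomorphic to $\B(\ell^2)$.
\end{theo}

\begin{coro}\label{banach}
Let $d\ge2$.

{\rm(a)} $\Hank_d$ is not isomorphic to a quotient of any space $L^\infty(\mu)$, and $\W_d$ is not isomorphic to a subspace of any space $L^1(\mu)$.

{\rm(b)} Neither space is isomorphic to a complemented subspace of a Banach lattice. In particular, $\W_d$ has no unconditional basis.

{\rm(c)} $\Hank_d$ fails the approximation property.
\end{coro}

All three assertions are false for $d=1$, by Nehari's theorem and the results of Maurey \cite{M} and Jones \cite{J}. Part (a) contradicts the statement of \cite{FL}, \cite{LTe}, and it also excludes any substitute for it: there is no bounded linear map at all from a space $L^\infty(\mu)$ onto $\Hank_d$.

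Theorems \ref{main} and \ref{structure} come from the following realization of arbitrary matrices. Indices of $k\times k$ matrices run from $0$ to $k-1$. For a matrix $A=(A_{ij})$, possibly with operator entries, we set $A^\tau=(A_{ji})$.

\begin{theo}\label{universal}
Let $k\ge1$, $\varepsilon>0$, and let $E$ be triangular. There are polynomials $b_{ij}$ and orthonormal polynomials $F_i$ in $\HH^2(\D^2)$, $0\le i,j<k$, all divisible by the first variable, with the following properties. For every scalar matrix $A$, the symbol $b_A=\sum A_{ij}b_{ij}$ satisfies
\begin{equation}\label{compress}
\Gamma_{b_A}(F_j,F_i)=A_{ij}+A_{ji},\qquad \Gamma^E_{b_A}(F_j,F_i)=A_{ij}.
\end{equation}
For every Hilbert space $\K$ and every matrix $A$ with entries in $\B(\K)$,
\begin{equation}\label{norm}
\Big\|\sum_{i,j}A_{ij}\otimes H_{b_{ij}}\Big\|\le4\|A+A^\tau\|+\varepsilon\|A\|.
\end{equation}
\end{theo}

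Part (i) of Theorem \ref{main} follows at once. Take $k=2$ and $A$ antisymmetric with $A_{01}=1$. Then $\|H_{b_A}\|\le\varepsilon$, whereas $\|\Pi_E(H_{b_A})\|\ge1$. By the closed graph theorem, $\Pi_E$ cannot map $\Hank_2$ into bounded operators.

\begin{remark}
The set $\{2^{m_1}3^{m_2}\ge2^{n_1}3^{n_2}\}$ is triangular. Hence the main triangle projection is also unbounded on multiplicative Hankel matrices $(b_{mn})_{m,n\ge1}$.
\end{remark}

Several ingredients have a history. Brevig and Perfekt \cite{BrP} placed matrices inside multiplicative Hankel forms by means of quadratic symbols, after removing the constant functions. With the constants present, one sees the Hilbert--Schmidt norm of the matrix, and this is the obstacle that we have to overcome. We do so with a critical branching process, which is a variant of Carleson's counterexample \cite{C}, on ordered groups as in \cite{HL}. The kernel $1/\ell$ is the classical example for triangular truncation \cite{KP}, and it was used for vector Carleson embeddings in \cite{NPTV}. The relation between operator-valued Hankel matrices and Schur multipliers goes back to Pisier \cite{P2}, and our transference lemma follows the method of \cite{CW}. We leave open the description of $\M_2$.

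Section 2 derives all the above results from Theorem \ref{universal}. That theorem is proved in Section 3, using only Doob's inequality and elementary Fourier analysis.

\section{The link between truncations and arbitrary matrices}

Let $M_k$ be the space of scalar $k\times k$ matrices. We apply Theorem \ref{universal} with $2k$ in place of $k$, $\varepsilon=1$ and any triangular set. Given $Z\in M_k$, let $A$ have $Z$ as its upper right block and zeros elsewhere, and put $b^Z=b_A$. Then
\begin{equation}\label{block}
\|H_{b^Z}\|\le5\|Z\|,\qquad \Gamma_{b^Z}(F_{k+j},F_i)=Z_{ij}.
\end{equation}

We shall also use the Riesz factorization: a polynomial $u$ in one variable is a product of $s+1$ functions of $\HH^2(\D)$ whose norms have product $\|u\|_{2/(s+1)}$. Bounded Hankel forms may be evaluated on these factors, as one sees by dilating them.

\begin{proof}[Proof of Theorem \ref{main}, {\rm(ii)} and {\rm(iii)}]
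Let $\psi\in\M_3$. By the closed graph theorem, it acts on $\Hank_3$ with some norm $C_\psi$. Call the variables $(\zeta,z,w)$. For $Z\in M_k$, define a $2k\times2k$ matrix with entries in $\B(\HH^2(\D))$ by
$$A_{i,k+j}=Z_{ij}H_{\zeta^{i+j}},\qquad 0\le i,j<k,$$
the other entries being zero. The form of $A$ is
$$\int_\T\sum_{i,j} Z_{ij}(\overline\zeta^{\,j}f_j)(\overline\zeta^{\,i}g_i),$$
so $\|A\|\le\|Z\|$. The same holds for $A^\tau$, and then for the block antidiagonal matrix $A+A^\tau$. By (\ref{norm}), the scalar symbol
$$b(\zeta,z,w)=\sum_{i,j}Z_{ij}\zeta^{i+j}b_{i,k+j}(z,w)$$
satisfies $\|H_b\|\le5\|Z\|$. Evaluate the multiplied form on $f=\sum\xi_j\zeta^jF_{k+j}$ and $g=\sum\eta_i\zeta^iF_i$. By (\ref{compress}), the result is $\sum\psi(i,j)Z_{ij}\xi_j\eta_i$. Therefore
$$\|(\psi(i,j)Z_{ij})\|\le5C_\psi\|Z\|$$
for all $k$ and $Z$, and $\psi$ is a Schur multiplier. This proves (ii).

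The indicator of $\{m\ge n\}$ belongs to $\M_1$ by \cite{BB}, and not to $\M_2$ by (i). Now let $\psi$ be the indicator of
$$\bigcup_{l\ge0}\{(m,n):2^l\le n\le m<2^{l+1}\}.$$
It is not a Schur multiplier, because triangular truncation on $M_k$ has norm at least $c\log k$ \cite{KP}. Let us prove that $\psi\in\M_2$. The multiplied matrix is block diagonal, so it suffices to consider polynomials $f,g$ whose $z$-frequencies lie in one interval $[2^l,2^{l+1})$. The form is then $\langle b,u\rangle$, where
$$u(z,w)=\sum_{m_1\ge n_1}\widehat f(n)\widehat g(m)z^{m_1+n_1}w^{m_2+n_2}.$$
For fixed $w$, the theorem of \cite{BB}, applied to all bounded symbols, gives $\|u(\cdot,w)\|_1\le C\|f(\cdot,w)\|_2\|g(\cdot,w)\|_2$. Hence $\|u\|_1\le C\|f\|_2\|g\|_2$.

Let $W$ be a holomorphic translate of a de la Vall\'ee Poussin kernel, with $\widehat W=1$ on $[2^{l+1},2^{l+2}]$ and $\|W\|_1\le C$. Then $u(z,w)=\int_\T W(z\overline\zeta)u(\zeta,w)\,d\zeta$, where Haar measures are always normalized. Factoring $W$ and $u(\zeta,\cdot)$ separately, we get
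$$|\langle b,u\rangle|\le\|H_b\|\,\|W\|_1\int_\T\|u(\zeta,\cdot)\|_1\,d\zeta\le C\|H_b\|\,\|f\|_2\|g\|_2.\qedhere$$
\end{proof}

\begin{proof}[Proof of Theorem \ref{structure}]
The symbols that depend only on two variables form a complemented subspace, so we may take $d=2$. Let $X$ be the $\ell^\infty$ sum of the spaces $M_k$. It contains $\B(\ell^2)$ as a complemented subspace: send an operator to the sequence of its upper left corners, and return by a weak limit along an ultrafilter. It is therefore enough to factor the identity of $X$ through $\Hank_2$.

Approximating uniformly bump functions on disjoint arcs, we find real trigonometric polynomials $\theta_k$, of degree $D_k$, such that
$$\sum_k\theta_k^2\le2,\qquad c_k:=\int\theta_k^4\Big/\int\theta_k^2\ge\frac12 .$$
For each $k$, take the polynomials of (\ref{block}), and let $d_k$ bound the $z$-degrees of the $b_{ij}$ and of the products $F_iF_j$. Choose integers $N_k>4D_k$ growing so fast that the intervals $I_k=[N_k-2D_k,d_kN_k+2D_k]$ are disjoint. For $(Z_k)\in X$, put
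$$b=\sum_kc_k^{-1}\theta_k(\overline z)^2\,b^{Z_k}(z^{N_k},w).$$
The $k$-th term is a holomorphic polynomial with $z$-frequencies in $I_k$.

Let $f,g$ be polynomials. Write
$$\theta_kf=\sum_rz^rf_r(z^{N_k},w),\qquad\theta_kg=\sum_rz^{-r}g_r(z^{N_k},w),$$
where $-D_k\le r<N_k-D_k$. The $z$-frequencies of $\theta_kf$ and $\theta_kg$ are at least $-D_k$, and $N_k>2D_k$, so all the $f_r$ and $g_r$ are holomorphic. The $k$-th term contributes $c_k^{-1}\sum_r\Gamma_{b^{Z_k}}(f_r,g_r)$ to $\Gamma_b(f,g)$. By (\ref{block}), this is at most $10\|Z_k\|\,\|\theta_kf\|_2\|\theta_kg\|_2$ in modulus. Summing, we get $\|H_b\|\le20\sup_k\|Z_k\|$.

For each $k$, the holomorphic polynomials
$$F_{k,i}=\|\theta_k\|_2^{-1}\theta_k(z)F_i(z^{N_k},w),\qquad0\le i<2k,$$
are orthonormal, and their products have $z$-frequencies in $I_k$. Since $N_k>4D_k$, we have $\Gamma_b(F_{k,k+j},F_{k,i})=(Z_k)_{ij}$. Compression to these families is thus a contraction from $\Hank_2$ to $X$, and it is a left inverse of $(Z_k)\mapsto H_b$.
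\end{proof}

\begin{proof}[Proof of Corollary \ref{banach}]
By (\ref{block}), the identity of $M_k$ factors through $\Hank_d$ with constant $5$.

Suppose that $\Hank_d$ is a quotient of $L^\infty(\mu)$. Then the trace classes $M_k^*$ embed uniformly in $L^\infty(\mu)^*$, which is an $L^1$ space. Let $\varphi_{ij}$ be the images of the matrix units. The trace norm is unchanged when rows and columns are multiplied by signs. Averaging over these signs and using Khintchine's inequality twice, we find that the trace norm of $Z$ is uniformly comparable to $\|(\sum|Z_{ij}\varphi_{ij}|^2)^{1/2}\|_1$. This is impossible, since the matrix with all entries $1$ and the Fourier matrix with unimodular entries have trace norms $k$ and $k^{3/2}$. The assertion on $\W_d$ in (a) follows by duality.

Gordon and Lewis \cite{GL} proved that the identity of $M_k$ cannot be factored through Banach lattices with constants independent of $k$. This gives (b) for $\Hank_d$, and then for $\W_d$ by duality. Finally, $\B(\ell^2)$ fails the approximation property \cite{Sz}, and this property passes to complemented subspaces. This gives (c).
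\end{proof}

\begin{proof}[Proof of Proposition \ref{multi}]
We argue by induction on $d$, with variables $(z,w)\in\D^d\times\D$. Denote by $\Gamma_b^\psi$ the multiplied $(s+1)$-linear form, and set $\alpha=(s-1)/2$. Let $(W_l)_{l\ge0}$ be a smooth Littlewood--Paley decomposition of $\N$. Thus $\sum_l\widehat W_l=1$ on $\N$, the spectrum of $W_l$ lies in $[0,2^{l+1}]$, and $\|W_l\|_{2/(s+1)}\le C2^{-l\alpha}$. For $\omega\in\T$, define a symbol on $\D^d$ by
$$\langle b_{l,\omega},u\rangle=\langle b,u(z)W_l(\overline\omega w)\rangle.$$
Factoring $W_l$ gives $\|H^{(s)}_{b_{l,\omega}}\|\le C2^{-l\alpha}\|H^{(s)}_b\|$.

Let $S_l$ be the projection on the $w$-frequencies at most $2^{l+1}$, with $S_{-1}=0$. For polynomials $f_0,\dots,f_s$,
$$\Gamma_b^\psi(f_0,\dots,f_s)=\sum_l\int_\T\Gamma^\psi_{b_{l,\omega}}\big(S_lf_0(\cdot,\omega),\dots,S_lf_s(\cdot,\omega)\big)\,d\omega.$$
Put $\delta=\frac{\alpha}{s+1}=\frac12-\frac1{s+1}>0$. By the induction hypothesis and H\"older's inequality, this sum is bounded by $C\|H_b^{(s)}\|\sum_l\prod_{i=0}^s t_l(f_i)$, where
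$$t_l(f)=2^{-l\delta}\|S_lf\|_{L^{s+1}(\T;\HH^2(\D^d))}\le C\sum_{l'\le l}2^{-(l-l')\delta}\|(S_{l'}-S_{l'-1})f\|_2 .$$
The last step is Bernstein's inequality. So $(t_l(f))$ has $\ell^2$ norm at most $C\|f\|_2$, and the conclusion follows.
\end{proof}

\section{Proof of Theorem \ref{universal}}

We identify $\K$ with an $\ell^2$ space, and write $u\cdot u'$ for its bilinear pairing and $|u|$ for its norm. The constants $C_k$ depend only on $k$.

We first reduce the problem to a torus of large dimension. Let $V$ be a finite set with two total orders $<_1$ and $<_2$, and let $G=\T^V\times\T^V$, with variables $x=(x_v)$ and $y=(y_v)$. The {\sl top} of a nonzero $m\in\Z^V$ for the order $<_1$ is the last $v$ with $m_v\ne0$. We write $m>_10$ when this coordinate is positive. This defines a total order on the group $\Z^V$, and $<_2$ gives another one. In a monomial $x^my^n$, the top of $m$ always refers to $<_1$, and that of $n$ to $<_2$.

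Let $\HH^2_G$ be the space of $f\in L^2(G;\K)$ whose monomials satisfy $m\ge_10$ and $n\ge_20$. For a bounded operator-valued function $b$ on $G$, put
$$\Gamma_b(f,g)=\int_Gb(\overline x,\overline y)f(x,y)\cdot g(x,y),$$
and let $\|b\|_G$ be the norm of this form on $\HH^2_G\times\HH^2_G$.

Given $D$, we say that positive integers $N_v,N'_v$ are {\sl $D$-lacunary} if
$$N_v>2D\sum_{v'<_1v}N_{v'},\qquad N'_v>2D\sum_{v'<_2v}N'_{v'}.$$
Then $\phi_1(m)=\sum m_vN_v$ and $\phi_2(n)=\sum n_vN'_v$ are strictly increasing on $[-D,D]^V$, for the first and the second order respectively. We write $\phi=(\phi_1,\phi_2)$, and denote by $b^\flat(z,w)$ the result of the substitution $x_v=z^{N_v}$, $y_v=w^{N'_v}$ in a trigonometric polynomial $b$.

\begin{lem}\label{transfer}
Let $\Sigma\subset\Z^V\times\Z^V$ be finite and $\eta>0$. For all large $D$, all $D$-lacunary integers and all $b$ with spectrum in $\Sigma$,
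$$\|H_{b^\flat}\|\le\|b\|_G+\eta\sum_{\sigma\in\Sigma}\|\widehat b(\sigma)\|.$$
\end{lem}

\begin{proof}
Let $Q$ be the set of integer points of $[-D,D]^V\times[-D,D]^V$. Take $D$ so large that $|Q\cap(\sigma-Q)|\ge(1-\eta)|Q|$ for $\sigma\in\Sigma$. Let $f,g$ be $\K$-valued holomorphic polynomials on $\D^2$. For $\mu\in\Z^2$, define $f_\mu,g_\mu$ on $G$, with spectrum in $Q$, by
$$\widehat{f_\mu}(\xi)=\widehat f(\mu+\phi(\xi)),\qquad\widehat{g_\mu}(\xi)=\widehat g(-\mu+\phi(\xi)),\qquad\xi\in Q.$$
Then $\sum_\mu\|f_\mu\|_2^2=|Q|\,\|f\|_2^2$, and likewise for $g$. Moreover,
$$\frac1{|Q|}\sum_\mu\Gamma_b(f_\mu,g_\mu)=\sum_{\sigma}\frac{|Q\cap(\sigma-Q)|}{|Q|}\sum_\mu\widehat b(\sigma)\widehat f(\mu)\cdot\widehat g(\phi(\sigma)-\mu).$$
This differs from $\Gamma_{b^\flat}(f,g)$ by at most $\eta\sum\|\widehat b(\sigma)\|\,\|f\|_2\|g\|_2$. It remains to see that $|\Gamma_b(f_\mu,g_\mu)|\le\|b\|_G\|f_\mu\|_2\|g_\mu\|_2$.

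Assume $f_\mu\ne0$, and let $m^0$ be the $<_1$-least point of $[-D,D]^V$ with $\phi_1(m^0)\ge-\mu_1$. The $x$-exponents $m$ of $f_\mu$ satisfy $m\ge_1m^0$. Those of $g_\mu$ satisfy $\phi_1(-m)\le-\mu_1\le\phi_1(m^0)$, so that $m\ge_1-m^0$. Define $n^0$ in the same way for $y$. Then $x^{-m^0}y^{-n^0}f_\mu$ and $x^{m^0}y^{n^0}g_\mu$ belong to $\HH^2_G$, and the form takes the same value on this pair.
\end{proof}

We now choose $V$. It is the set of vertices of a planar rooted tree, which depends on an integer $L$. The vertices of generations $0,\dots,L-1$ have two children. Those of generation $L$ are called {\sl stems} and have $k$ children, the {\sl leaves}, which receive the colours $0,\dots,k-1$. The letters $p,q$ always denote leaves, $\iota(p)$ is the colour of $p$, and $p<q$ means that $p$ is to the left of $q$.

We set $v<_1v'$ if $v$ is a strict ancestor of $v'$ or lies to its left, and $v<_2v'$ if $v$ is a strict ancestor of $v'$ or lies to its right. For both orders, the subtree $V_v$ formed by $v$ and its descendants is an interval beginning at $v$. On the leaves, the two orders are opposite.

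For $v$ of generation less than $L$, let $\chi_v$ be the indicator of the set $\{{\rm Re}\,(x_v\overline y_v)>0\}$. For any vertex $v$, let $a_v$ be the product of the $\chi_{v'}$ over the strict ancestors $v'$ of generation less than $L$. We say that $v$ is {\sl alive} where $a_v=1$. The number $M$ of living stems has mean $1$. The probability $\pi_L$ that $M>0$ satisfies $\pi_0=1$ and $\pi_{L+1}=\pi_L-\pi_L^2/2$, so that
\begin{equation}\label{extinct}
\int_GM=1,\qquad\pi_L\to0\quad(L\to\infty).
\end{equation}

Let $\E^x_v$ be integration in all the variables $x_{v'}$ with $v'\ge_1v$, and $\E^y_v$ integration in all the $y_{v'}$ with $v'\ge_2v$. Put $\E_v=\E^x_v\E^y_v$. Two applications of Doob's inequality give
\begin{equation}\label{doob}
\|\sup_v|\E_vf|\,\|_2\le4\|f\|_2 .
\end{equation}

The next estimate is a Carleson embedding. It is uniform in $L$ only because $f$ belongs to $\HH^2_G$, as the indicator of $\{M>0\}$ shows.

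\begin{lem}\label{carleson}
For $f\in\HH^2_G$, one has $\displaystyle\sum_p\int_Ga_p|\E_pf|^2\le C_k\|f\|_2^2$.
\end{lem}

\begin{proof}
The functions $a_p$ are invariant under $(x,y)\mapsto(\zeta x,\zeta y)$, $\zeta\in\T^V$. So both sides split according to the value of $m+n$, and we may assume that all the monomials $x^my^n$ of $f$ have the same sum $m+n=c\in\Z^V$.

Let $S$ be the set of vertices $v$ such that $c$ does not vanish identically on $V_v$. Let $R$ be the set of vertices outside $S$ whose parent is in $S$. If $S$ is empty, let $R$ consist of the root. A leaf in $S$ has $c_p\ne0$, so $\E_pf=0$. Every other leaf lies in $V_\rho$ for exactly one $\rho\in R$. We claim that
\begin{equation}\label{claim}
\E_pf=\E_\rho f\qquad\text{for }p\in V_\rho,\ \rho\in R.
\end{equation}

Let $x^my^n$ be a monomial of $f$ which is kept by $\E_p$. On $V_\rho$ we have $m=-n$. At a vertex which is not a strict ancestor of $p$, one of $m,n$ vanishes, hence both do if this vertex is in $V_\rho$. Suppose that $m$ is not zero on $V_\rho$, and let $v$ be the deepest ancestor of $p$ in $V_\rho$ with $m_v\ne0$. Since $V_\rho$ is an interval containing $p$ for both orders, $v$ is the top of $m$ and also of $n$. Then $m_v>0$ and $n_v>0$, which contradicts $m_v=-n_v$. So $m$ and $n$ vanish on $V_\rho$, and the monomial is kept by $\E_\rho$. The converse is clear, and (\ref{claim}) follows.

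Neither $a_\rho$ nor $\E_\rho f$ depends on the variables of $V_\rho$. The integral of $\sum_{p\in V_\rho}a_p$ in these variables is at most $ka_\rho$. It is therefore enough to prove that
\begin{equation}\label{roots}
\sum_{\rho\in R}\int_Ga_\rho|\E_\rho f|^2\le C_k\|f\|_2^2 .
\end{equation}
This is obvious if $S$ is empty. Otherwise, let $t_1,\dots,t_J$ be the vertices of $S$ with no child in $S$, listed from left to right. Note that $c_{t_i}\ne0$. For $0\le j\le J$, let $R_j$ be the set of $\rho\in R$ with exactly $j$ of the $t_i$ to their left. For $\rho\in R_j$, the parent of $\rho$ lies on the path from the root to $t_j$ or to $t_{j+1}$, and the $t_i$ with $i\ge j+2$ are to the right of $\rho$.

Let $f_j$ be the part of $f$ formed by the monomials with $n_{t_i}=0$ for $i\le j$ and $m_{t_i}=0$ for $i\ge j+2$. Then $\E_\rho f=\E_\rho f_j$ for $\rho\in R_j$. Since $c_{t_i}\ne0$, a monomial occurs in at most two of the $f_j$. Hence $\sum\|f_j\|_2^2\le2\|f\|_2^2$.

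It remains to bound $\sum\int a_\rho|\E_\rho f_j|^2$ by $C_k\|f_j\|_2^2$ when the sum runs over the $\rho\in R$ whose parent lies on the path to one given $t_i$. At most $2k+3$ of these $\rho$ are children of $t_i$ or have generation at least $L$, and each of them contributes at most $\|f_j\|_2^2$. Any other $\rho$ has a sibling $\rho'$ on the path, of generation less than $L$. The sets $\Omega_\rho=\{a_{\rho'}=1,\ \chi_{\rho'}=0\}$ are pairwise disjoint. Now $a_{\rho'}=a_\rho$, and one of the two variables $x_{\rho'},y_{\rho'}$ is absent from $a_\rho|\E_\rho f_j|^2$. Integrating first in that variable, we get
$$\int_Ga_\rho|\E_\rho f_j|^2=2\int_{\Omega_\rho}|\E_\rho f_j|^2.$$
By (\ref{doob}), these terms add up to at most $32\|f_j\|_2^2$. This proves (\ref{roots}).
\end{proof}

We need a similar bound for pairs of leaves. Define the {\sl rank} $r(p)$ as the number of living stems from the leftmost stem up to the stem of $p$, included. For $p<q$ and $\ell\ge1$, put
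$$\Omega^\ell_{pq}=\{a_p=a_q=1,\ r(q)-r(p)=\ell\}.$$
This set is determined by the $\chi_v$ attached to the ancestors of the stems lying between those of $p$ and $q$, both included. All these vertices satisfy
\begin{equation}\label{adapted}
v<_1q\quad\text{and}\quad v<_2p .
\end{equation}

\begin{lem}\label{pairs}
For $f\in\HH^2_G$ and $\ell\ge1$,
$$\sum_{p<q}\int_{\Omega^\ell_{pq}}|\E^x_q\E^y_pf|^2\le C_k\,\ell\,\|f\|_2^2 .$$
\end{lem}

\begin{proof}
We may restrict $q$ to one colour. Then, for each $p$, the sets $\Omega^\ell_{pq}$ are disjoint and contained in $\{a_p=1\}$. Write
$$\E^x_q\E^y_pf=\E_pf+(\E^x_q-\E^x_p)\E^y_pf.$$
The first term is handled by Lemma \ref{carleson}. For the second, we use that $q$ is a stopping time in the variable $x$. Let $\Delta_v$ be the projection on the monomials whose $x$-exponent has top $v$. For $v\ge_1p$, put
$$I_{p,v}=a_p-\sum_{q:\ p<q,\ q\le_1v}{\bf1}_{\Omega^\ell_{pq}}\in\{0,1\}.$$
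By (\ref{adapted}), this function depends only on $y$ and on the $x_{v'}$ with $v'<_1v$. So the terms of the sum $\sum_{v\ge_1p}I_{p,v}\Delta_v\E^y_pf$ are orthogonal. On $\Omega^\ell_{pq}$, this sum equals $(\E^x_q-\E^x_p)\E^y_pf$. Consequently,
$$\sum_{p<q}\int_{\Omega^\ell_{pq}}|(\E^x_q-\E^x_p)\E^y_pf|^2\le\sum_v\int_G\sum_{p\le_1v}I_{p,v}|\E^y_p\Delta_vf|^2 .$$
Fix $v$ and a point of $G$, and let $r_0$ be the largest rank of a living leaf $p\le_1v$, if there is one. If $p$ is alive and $r(p)+\ell<r_0$, then all the leaves of the living stem of rank $r(p)+\ell$ precede $v$, so $I_{p,v}=0$. Hence at most $k(\ell+1)$ leaves have $I_{p,v}=1$. By Doob's inequality in $y$, the right-hand side is at most
$$4k(\ell+1)\sum_v\|\Delta_vf\|_2^2\le4k(\ell+1)\|f\|_2^2.\qedhere$$
\end{proof}

We can now define the symbols. Fix an integer $\ell_0\ge1$, and put $h=\sum_{\ell=1}^{\ell_0}1/\ell$. Let $\kappa(\ell)=1/(h\ell)$ for $1\le\ell\le\ell_0$, and $\kappa(\ell)=0$ otherwise. Since the partial sums of $\sum\sin(\ell\theta)/\ell$ are uniformly bounded,
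\begin{equation}\label{kappa}
\sum_\ell\kappa(\ell)=1,\qquad\sum_\ell\ell\kappa(\ell)^2=\frac1h,\qquad\Big|\sum_\ell\kappa(\ell)\sin\ell\theta\Big|\le\frac Ch .
\end{equation}
Set $e_p=x_py_p$ and, for $p<q$,
$$K_{pq}=a_pa_q\,\kappa(r(q)-r(p)).$$
The function $K_{pq}$ is invariant under $(x,y)\mapsto(\overline x,\overline y)$, and it vanishes when $p$ and $q$ have the same stem.

\begin{prop}\label{model}
For every $k\times k$ matrix $A$ with entries in $\B(\K)$, the symbol $b=\sum_{p<q}K_{pq}e_pe_qA_{\iota(q)\iota(p)}$ satisfies
$$\|b\|_G\le3\|A+A^\tau\|+C_kh^{-1/2}\|A\| .$$
\end{prop}

\begin{proof}
Let $\Gamma_{pq}$ be the form given by the term $(p,q)$ of $b$, and let $f,g\in\HH^2_G$. Let $X_q$ be the projection on the monomials whose $x$-exponent has top $q$, with coordinate $1$ there. Define $Y_p$ in the same way for $y$.

By (\ref{adapted}), $K_{pq}e_pe_q$ is in the range of $X_qY_p$. No cancellation occurs at the top when two nonnegative exponents are added. So, if a monomial of $f$ and a monomial of $g$ contribute to $\Gamma_{pq}(f,g)$, one of them is kept by $X_q$ and the other by $\E^x_q$. In the same way, one of them is kept by $Y_p$ and the other by $\E^y_p$. The four cases give
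\begin{align*}
\Gamma_{pq}(f,g)={}&\Gamma_{pq}(\E^x_q\E^y_pf,X_qY_pg)+\Gamma_{pq}(X_qY_pf,\E^x_q\E^y_pg)\\
&+\Gamma_{pq}(X_qf,Y_pg)+\Gamma_{pq}(Y_pf,X_qg).
\end{align*}

The projections $X_qY_p$ are mutually orthogonal. By the Cauchy--Schwarz inequality, Lemma \ref{pairs} and (\ref{kappa}), the sum over $p<q$ of the first terms is at most
$$\|A\|\Big(\sum_{p<q}\int_GK_{pq}^2|\E^x_q\E^y_pf|^2\Big)^{1/2}\|g\|_2\le C_kh^{-1/2}\|A\|\,\|f\|_2\|g\|_2 .$$
The second terms are treated in the same way.

The last two terms have to be estimated together. If $U=(U_p)$ and $U'=(U'_p)$ are two families of mutually orthogonal projections, put
$$\Phi(U,U')=\sum_{p<q}\big[\Gamma_{pq}(U_pf,U'_qg)+\Gamma_{pq}(U_qf,U'_pg)\big].$$
Let $Z_p=X_pY_p$. In $\Gamma_{pq}(X_pf,Y_qg)$, the first argument is annihilated by $X_q$ and the second by $Y_p$. By the four cases above, only the parts $Y_pX_pf$ and $X_qY_qg$ contribute. Thus
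$$\Gamma_{pq}(X_pf,Y_qg)=\Gamma_{pq}(Z_pf,Z_qg),\qquad\Gamma_{pq}(Y_qf,X_pg)=\Gamma_{pq}(Z_qf,Z_pg),$$
the second identity being obtained by symmetry. It follows that
\begin{equation}\label{three}
\sum_{p<q}\big[\Gamma_{pq}(X_qf,Y_pg)+\Gamma_{pq}(Y_pf,X_qg)\big]=\Phi(X,Y)+\Phi(Y,X)-\Phi(Z,Z).
\end{equation}

Now let $T_{qp}=T_{pq}=K_{pq}A_{\iota(q)\iota(p)}$ for $p<q$, and $T_{pp}=0$. Then
$$\Phi(U,U')=\int_G\sum_{p,q}T_{qp}(\overline e_pU_pf)\cdot(\overline e_qU'_qg),$$
so that $|\Phi(U,U')|\le\sup_G\|T\|\,\|f\|_2\|g\|_2$. At a given point of $G$, the matrix $T$ is supported by the living leaves. Label them by rank and colour. Then $T$ is a finite block Toeplitz matrix. Its block $(r,r')$ is $\kappa(r-r')A$ for $r\ge r'$, and $\kappa(r'-r)A^\tau$ for $r<r'$. Its norm is at most the supremum of the norm of its symbol
$$\Big(\sum_\ell\kappa(\ell)\cos\ell\theta\Big)(A+A^\tau)+i\Big(\sum_\ell\kappa(\ell)\sin\ell\theta\Big)(A-A^\tau).$$
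Since $\|A^\tau\|\le k\|A\|$, (\ref{kappa}) gives $\|T\|\le\|A+A^\tau\|+C_kh^{-1}\|A\|$. We conclude by (\ref{three}).
\end{proof}

\begin{proof}[End of the proof of Theorem \ref{universal}]
First choose $\ell_0$ so that $\frac43C_kh^{-1/2}\le\varepsilon/2$, where $C_k$ is the constant of Proposition \ref{model}. Given two colours $i,j$, let $\sum^{ij}$ denote the sum over the pairs $p<q$ with $\iota(q)=i$ and $\iota(p)=j$. There are $(M-\ell)_+$ pairs of living stems whose ranks differ by $\ell$. By (\ref{extinct}) and (\ref{kappa}),
$$\sum\nolimits^{ij}\int_GK_{pq}a_pa_q=\sum_\ell\kappa(\ell)\int_G(M-\ell)_+\ge1-\ell_0\pi_L .$$
Choose $L$ so that this is at least $4/5$.

Next, convolve $K_{pq}$ and $a_p$ with a product Fej\'er kernel in the variables of generation less than $L$. We get real trigonometric polynomials $\tilde K_{pq}$ and $\tilde a_p$, which involve no new variables and are still invariant under conjugation. If the order of the kernel is large enough,
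$$\lambda:=\sum\nolimits^{ij}\int_G\tilde K_{pq}\tilde a_p\tilde a_q\ge\frac34,\qquad\nu^2:=\sum_{\iota(p)=i}\|\tilde a_p\|_2^2\in(0,1].$$
These two numbers do not depend on the colours. Put
$$\beta_{ij}=\frac{\nu^2}\lambda\sum\nolimits^{ij}\tilde K_{pq}e_pe_q,\qquad\varphi_i=\frac1\nu\sum_{\iota(p)=i}\tilde a_pe_p .$$
The $\varphi_i$ are orthonormal. Every monomial of $\beta_{ij}$ or of $\tilde a_pe_p$ has strictly positive exponents for both orders. Convolution with a Fej\'er kernel is an average of rotations, and rotations preserve $\|\cdot\|_G$. So Proposition \ref{model} gives
\begin{equation}\label{onG}
\Big\|\sum A_{ij}\beta_{ij}\Big\|_G\le4\|A+A^\tau\|+\frac\varepsilon2\|A\| .
\end{equation}

Let $\Sigma$ be the union of the spectra of the $\beta_{ij}$. Take $\eta$ so small that the error in Lemma \ref{transfer}, for $b=\sum A_{ij}\beta_{ij}$, is at most $\varepsilon\|A\|/2$ for all $A$. Take $D$ as in that lemma, and so large that $Q$ contains $\Sigma$, the spectra of the $\tilde a_pe_p$, and the sums of any two of these spectra.

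Choose $D$-lacunary integers as follows. Fix the $N'_v$ first, so that only finitely many $w$-frequencies can occur. Then choose the $N_v$ one after the other, in the order $<_1$. When we reach a leaf $q$, the polynomials $(\tilde a_pe_p)^\flat$ with $p<q$ are already determined, and the $z$-frequencies of $(\tilde a_qe_q)^\flat$ tend to infinity with $N_q$. Since $E$ is triangular, we can take $N_q$ so large that
\begin{equation}\label{order}
(m,n)\in E\quad\text{and}\quad(n,m)\notin E
\end{equation}
whenever $m$ is a frequency of $(\tilde a_qe_q)^\flat$ and $n$ is a frequency of $(\tilde a_pe_p)^\flat$ with $p<q$.

Set $b_{ij}=\beta_{ij}^\flat$ and $F_i=\varphi_i^\flat$. As $\phi$ is injective and preserves the orders on $Q$, these are holomorphic polynomials divisible by $z$, and the $F_i$ are orthonormal. Inequality (\ref{norm}) follows from (\ref{onG}) and Lemma \ref{transfer}.

The injectivity of $\phi$ also allows us to compute the forms on $G$. No monomial of $\beta_{ij}$ contains the square of a leaf variable. So the entries of $H_{b_A}$ between two frequencies of the same $(\tilde a_pe_p)^\flat$ are all zero. For $p<q$ and scalar $A$, integration in the leaf variables gives
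$$\Gamma_{b_A}\big((\tilde a_pe_p)^\flat,(\tilde a_qe_q)^\flat\big)=\frac{\nu^2}\lambda A_{\iota(q)\iota(p)}\int_G\tilde K_{pq}\tilde a_p\tilde a_q .$$
Expand $\Gamma_{b_A}(F_j,F_i)$ as a sum over pairs of leaves. The pairs in which the leaf of $F_j$ is to the left of the leaf of $F_i$ contribute $A_{ij}$, by the definition of $\lambda$. Those in the opposite position contribute $A_{ji}$, since the form is symmetric. By (\ref{order}), the truncation keeps the former and deletes the latter. This proves (\ref{compress}), and the theorem.
\end{proof}

\end{document}
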